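\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\mathrm{sm}}

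\title{Counting smooth hypersurfaces over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an asymptotic formula for the number of smooth hypersurfaces of degree $d$ in $\P^n$ over any global field, up to projective equivalence, for all $n\geq 2$ and $d\geq 3$ other than plane cubics. Hypersurfaces are ordered by the height of a minimal equation; over a function field this is the ordering by minimal discriminant. The count exceeds the expected one by a power of the height, and almost all hypersurfaces have a rational Eckardt point. Outside an explicit thin set we obtain a second asymptotic formula, with the expected exponent. The proof combines reduction theory with a convexity argument on the cone of weights that a smooth form can carry.
\end{abstract}

\maketitle

\section{Introduction}

Brumer and McGuinness \cite{BM} predicted the number of elliptic curves over $\QQ$ with bounded minimal discriminant, and their question makes sense for any class of varieties with a discriminant. Over function fields there are precise answers for elliptic curves \cite{dJ, BPS, Ach} and for hyperelliptic curves with a marked Weierstrass point and restricted degenerations \cite{HP}. These curves have Weierstrass equations, so that, away from small characteristics, the problem concerns a weighted projective stack.

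Here we solve the counting problem for smooth hypersurfaces, which have no such normal form. Throughout, $K$ is a global field of any characteristic, and
\[ n\geq 2,\qquad d\geq 3,\qquad (n,d)\neq(2,3). \]

Let $V$ be the space of forms of degree $d$ in $x_0,\dots,x_n$. For a finite place $v$ put $\calB_v=V(\calO_v)$, and for an archimedean place let $\calB_v$ be the unit ball of a fixed norm on $V(K_v)$. The \textit{height} of a smooth hypersurface $X=\{f=0\}\subset\P^n_K$ is
\[ H(X)=\prod_v H_v(f),\qquad H_v(f)=\inf\left\{|c^{n+1}\det(g)^d|_v : f\in c\cdot g\calB_v\right\}, \]
where $c\in K_v^\times$, $g\in\GL_{n+1}(K_v)$, and the absolute values satisfy the product formula. If $K$ is a function field over $\F_q$, and $\mathfrak{D}_X$ is the minimal discriminant divisor of $X$, then
\begin{equation}\label{eqn:disc}
H(X)^{(d-1)^n}=q^{\deg\mathfrak{D}_X}.
\end{equation}
If $K=\QQ$ and $f$ is an integral equation of minimal discriminant, then $H(X)$ is the least value of $\|gf\|^{n+1}$ over real matrices $g$ of determinant $\pm1$. This is the analogue of the naive height of an elliptic curve.

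Let $N(B)$ be the number of $\mathrm{PGL}_{n+1}(K)$-classes of smooth hypersurfaces of degree $d$ with $H(X)\leq B$. Each class has weight $1/|\Aut(X)|$, where $\Aut(X)$ is the stabilizer in $\mathrm{PGL}_{n+1}(K)$. Over a function field we take $B\in q^{\Z}$, and the leading constant in an asymptotic formula is understood to be a positive periodic function of $\log_qB$. Set
\[ b=\frac{1}{n+1}\binom{n+d}{n}\qquad\text{and}\qquad a=b+\frac{1}{d(d-2)}\left(\binom{n+d-1}{n}-nd\right). \]
We always have $a>b$. A typical form with coefficients of size $T$ has height about $T^{n+1}$, so counting coefficients suggests that $N(B)$ grows like $B^b$. Our first theorem shows that it does not. Recall that $x\in X$ is an \textit{Eckardt point} if the tangent hyperplane at $x$ cuts $X$ in a cone with vertex $x$. On a plane curve, this is a point whose tangent line has contact of order $d$.

\begin{mainthm}\label{thm:A}
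There is $c>0$ such that
\[ N(B)\sim c\,B^{a}\qquad\text{as }B\to\infty. \]
The hypersurfaces without a $K$-rational Eckardt point contribute $O(B^{a-\eta})$ to $N(B)$, for some $\eta>0$.
\end{mainthm}

The groups $\Aut(X)$ have bounded order. Hence, with or without weights, $100\%$ of smooth hypersurfaces have a rational Eckardt point, and in particular a rational point. For instance, $100\%$ of smooth plane quartics have a rational hyperflex. By contrast, when one counts equations over $\QQ$ by the size of their coefficients, Poonen and Voloch \cite{PV} conjecture that $0\%$ have a rational point once $d>n+1$.

The expected exponent reappears after a thin set is removed. We call a subset of $V(K)$ \textit{thin} if it lies in a finite union of sets $\pi(Y(K))$, where $Y$ is an irreducible variety and $\pi\colon Y\to V$ is either not dominant or generically finite of degree at least two. Definition \ref{defn:Z} gives an explicit set $Z\subset V(K)$, invariant under scaling and changes of coordinates. Let $N^\circ(B)$ be the part of $N(B)$ coming from forms outside $Z$.

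\begin{mainthm}\label{thm:B}
The set $Z$ is thin, and there is $c^\circ>0$ such that
\[ N^\circ(B)\sim c^\circ B^{b}\qquad\text{as }B\to\infty. \]
\end{mainthm}

Both constants arise from the adelic integral (\ref{eqn:J}). Table \ref{table} lists some exponents.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & $a$ & $b$ & $a/(d-1)^n$ & $b/(d-1)^n$\\ \hline
plane quartics & $21/4$ & $5$ & $7/12$ & $5/9$\\ \hline
plane quintics & $22/3$ & $7$ & $11/24$ & $7/16$\\ \hline
cubic surfaces & $16/3$ & $5$ & $2/3$ & $5/8$\\ \hline
quartic surfaces & $39/4$ & $35/4$ & $13/36$ & $35/108$\\ \hline
cubic threefolds & $8$ & $7$ & $1/2$ & $7/16$\\ \hline
\end{tabular}
\medskip
\caption{The exponents in Theorems \ref{thm:A} and \ref{thm:B}. The last two columns are the exponents with respect to the norm of the minimal discriminant over a function field.}
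\label{table}
\end{table}

\subsection{Outline of the proof}
The argument has three parts:
\begin{enumerate}
\item write $N(B)$ as an average, over all adelic lattices, of a weighted number of integral equations;
\item bound the contribution of the lattices of shape $\mu\in\R^{n+1}$ in terms of a convex function $\varphi(\mu)$, and maximize this function;
\item evaluate the contribution near the maximizing ray by a sieve.
\end{enumerate}

In step (1), a hypersurface can have several minimal equations at a place where its reduction is not stable in the sense of geometric invariant theory. We compensate with a product of local weights (Lemma \ref{lem:weights}).

Step (2) determines the exponents. A very skew lattice forces many coefficients to vanish, so smoothness confines $\mu$ to a cone, for which we find explicit generators (Lemma \ref{lem:cone}). For a fixed height, $\varphi$ is largest in the single direction $(-1,0,\dots,0,d-1)$. The coefficients that vanish there are the ones whose vanishing produces an Eckardt point. For forms outside $Z$, a tangent space computation moves the maximum to the balanced direction $(1,\dots,1)$.

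Step (3) treats these two directions together. Its geometric input is that non-stable forms have codimension at least two in the relevant affine spaces (Lemma \ref{lem:codim}).

\subsection{Context and related work}
The closest earlier results are the counts of de Jong \cite{dJ}, Han--Park \cite{HP} and Bejleri--Park--Satriano \cite{BPS}; see \cite{Ach, Ayt} for base curves of higher genus and \cite{DH} for modular curves. Plane cubics, which we exclude, are counted in the work of de Jong and of Bhargava--Shankar \cite{BS} on $3$-Selmer groups. Plane quartics with a marked hyperflex form the family studied by Thorne \cite{Tho}. As far as we know, the order of magnitude of $N(B)$ had not been determined for any pair $(n,d)$ in our range.

Theorem \ref{thm:B} has the shape of the Batyrev--Manin conjectures for stacks \cite{ESZB, DY}, and the need for thin sets is familiar from the case of varieties \cite{LST}. We do not compare $H$ with the heights used in those conjectures. It is built from the minimal equations studied by Koll\'ar \cite{Kol} and Elsenhans--Stoll \cite{ES}; allowing extensions of the local fields would lead to an invariant-theoretic height as in \cite{Zha}. Over a number field $H$ is not a function of the discriminant alone, and we do not treat the ordering by discriminant there.

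Averaging over lattices and analyzing the cusp separately is Bhargava's method \cite{Bha, BS}. Its function field form, a sum over vector bundles, appears in \cite{dJ}. The sieve is due to Ekedahl \cite{Eke} and Poonen \cite{Poo}.

\subsection{Plan of the paper}
Section \ref{sec:heights} introduces the local weights and the integral formula. Section \ref{sec:cone} maximizes $\varphi$ and defines $Z$. The sieve is carried out in \S\ref{sec:sieve}, and Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:count}.

\section{Heights and minimal equations}\label{sec:heights}

\subsection{Forms and weights}
The group
\[ G=(\GL_{n+1}\times\mathbb{G}_m)/\{(t,t^{-d})\} \]
acts on $V$ by linear substitutions and scaling, and it has the character $\chi(g,c)=c^{n+1}\det(g)^d$. The discriminant $\Delta$ is a polynomial on $V$ with integer coefficients. Over any field its zero set is the irreducible hypersurface of singular forms, and
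\begin{equation}\label{eqn:semiinv}
\Delta(\gamma f)=\chi(\gamma)^{(d-1)^n}\Delta(f);
\end{equation}
see \cite{Dem}. Write $V^{\sm}=\{\Delta\neq0\}$. By Hilbert's Theorem 90, the $G(K)$-orbits on $V^{\sm}(K)$ are the classes we wish to count, and the stabilizers are the groups $\Aut(X)$. The action of $G$ on $V^{\sm}$ is proper \cite[Corollary 2.5 and Proposition 4.2]{GIT}.

\begin{notn}
Cocharacters of the diagonal torus of $G$ are vectors $\mu\in(\frac1d\Z)^{n+1}$ whose entries differ by integers. Such a vector acts on the monomial $x^\alpha$ with weight $\alpha\cdot\mu$. We call $\mu\in\R^{n+1}$ \textit{increasing} if $\mu_0\leq\dots\leq\mu_n$. In that case we set
\[ W_\mu=\operatorname{span}\{x^\alpha:\alpha\cdot\mu\geq0\},\qquad h(\mu)=d\sum_i\mu_i,\qquad r(\mu)=\sum_{i<j}(\mu_j-\mu_i). \]
Thus $h(\mu)$ is the weight of $\chi$. The subspace $W_\mu$ is preserved by the parabolic subgroup $P_\mu\subset G$ whose roots are those of non-negative weight. Only finitely many pairs $(P_\mu,W_\mu)$ occur.
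\end{notn}

\begin{defn}
Let $\Sigma\subset V$ be the union of the sets $G\cdot W_\mu$ over all increasing $\mu\neq0$ with $h(\mu)\leq0$.
\end{defn}

Since $G/P_\mu$ is proper, $\Sigma$ is a closed subset of $V$ defined over $\Z$. It is the locus of non-stable forms. It contains no smooth form, as Lemma \ref{lem:cone} will also show.

\subsection{Local weights}
For $f\in V^{\sm}(K_v)$ we have $H_v(f)=\inf\{|\chi(\gamma)|_v:f\in\gamma\calB_v\}$, so that $H_v(\gamma f)=|\chi(\gamma)|_vH_v(f)$. By (\ref{eqn:semiinv}) this infimum is positive. At a finite place, $H_v(f)^{(d-1)^n}$ is the ratio of $|\Delta(f)|_v$ to the absolute value of the minimal discriminant. The product formula now shows that $H(X)$ is well defined and gives (\ref{eqn:disc}).

Fix Haar measures on the groups $G(K_v)$, with $G(\calO_v)$ of volume one. Fix also a real number $\theta>1$ if $K$ is a number field, and put $\theta=1$ otherwise.

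\begin{lem}\label{lem:weights}
There are bounded functions $w_v\colon V(K_v)\to\R_{\geq0}$ of bounded support, continuous on $V^{\sm}(K_v)$ and zero elsewhere, with the following properties.
\begin{enumerate}
\item For finite $v$, the function $w_v$ is $G(\calO_v)$-invariant, supported on $V(\calO_v)$, and at most one. It equals one on the forms whose reduction is not in $\Sigma$.
\item For $f\in V^{\sm}(K_v)$ we have $\int_{G(K_v)}w_v(\gamma^{-1}f)\,d\gamma=1$.
\item Put $w=\prod_vw_v$. If $f\in V^{\sm}(K)$ defines $X$, and $w(\gamma^{-1}f)\neq0$ for an adelic point $\gamma\in G(\A)$, then $\theta^{-1}H(X)\leq|\chi(\gamma)|\leq\theta H(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C\subset V^{\sm}(K_v)$ and $C'\subset V(K_v)$ be compact, and let $t>0$. Then
\begin{equation}\label{eqn:compact}
\{\gamma\in G(K_v):|\chi(\gamma)|_v\leq t,\ C\cap\gamma C'\neq\varnothing\}\quad\text{is compact}.
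\end{equation}
Indeed, by (\ref{eqn:semiinv}) the elements of $C'$ involved have discriminant bounded away from zero, so properness applies. It follows that the infimum defining $H_v$ is attained and that $H_v$ is lower semicontinuous. It is also upper semicontinuous, because $\calB_v$ is either open or contained in the interior of every larger ball.

Suppose that $v$ is finite. Let $\Gamma(f)$ be the set of $\gamma$ attaining the infimum. By (\ref{eqn:compact}) it is a non-empty finite union of cosets $\gamma G(\calO_v)$, and it is locally constant in $f$. Also $\Gamma(\gamma f)=\gamma\Gamma(f)$. Put $w_v(f)=1/\vol\Gamma(f)$ if $1\in\Gamma(f)$, and $w_v(f)=0$ otherwise. Then (2) holds, and $H_v(f)=1$ whenever $w_v(f)\neq0$.

Only the last assertion of (1) needs an argument. Suppose that $f$ and $\gamma^{-1}f$ are integral and that $|\chi(\gamma)|_v\leq1$. Write $\gamma=k_1\,\mu(\pi^{-1})\,k_2$ with $k_i\in G(\calO_v)$, $\pi$ a uniformizer, and $\mu$ increasing. Then $h(\mu)\leq0$, and the reduction of $k_1^{-1}f$ lies in $W_\mu$. If the reduction of $f$ is not in $\Sigma$, this forces $\mu=0$. Hence $\Gamma(f)=G(\calO_v)$ and $w_v(f)=1$. (The assertion concerns smooth $f$, since $w_v$ vanishes on singular forms.)

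Suppose that $v$ is archimedean. Write $G(K_v)=G^1\times\R_{>0}$, where $G^1$ is the kernel of $|\chi|_v$, and decompose the Haar measure as $d\gamma^1\,dt/t$ with $t=|\chi|_v$. Choose a continuous $\psi\geq0$, supported near $1$, with $\int\psi(t)\,dt/t=1$. Choose a continuous $\rho\geq0$ of compact support on $V(K_v)$, equal to one on a large ball. For smooth $f$ with $\psi(H_v(f))\neq 0$ put
\[ w_v(f)=\frac{\psi(H_v(f))\,\rho(f)}{\int_{G^1}\rho(\gamma^{-1}f)\,d\gamma^1}, \]
and put $w_v(f)=0$ otherwise. The denominator is finite and continuous by (\ref{eqn:compact}). It is bounded below, since the $G^1$-orbit of $f$ meets $2\calB_v$. Integrating first over $G^1$ gives (2). If the support of $\psi$ is small enough, we also get (3).
\end{proof}

For a $G(K)$-invariant set $Y\subset V^{\sm}(K)$, let $N_Y(B)$ be the part of $N(B)$ coming from $Y$, and put
\[ \Theta_Y(\gamma)=\sum_{f\in Y}w(\gamma^{-1}f),\qquad I_Y(B)=\int_{\substack{G(K)\backslash G(\A)\\ |\chi(\gamma)|\leq B}}\Theta_Y(\gamma)\,d\gamma. \]

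\begin{cor}\label{cor:unfold}
We have $N_Y(B/\theta)\leq I_Y(B)\leq N_Y(\theta B)$.
\end{cor}

\begin{proof}
After unfolding, the orbit of $f$ contributes $|\Aut(X)|^{-1}\int_{|\chi(\gamma)|\leq B}w(\gamma^{-1}f)\,d\gamma$, where $\gamma$ now runs over $G(\A)$. Apply parts (2) and (3) of Lemma \ref{lem:weights}.
\end{proof}

\section{The weights of a smooth form}\label{sec:cone}

For increasing $\mu$ define
\[ \varphi(\mu)=\sum_\alpha\max(\alpha\cdot\mu,0)-r(\mu)\qquad\text{and}\qquad e(\mu)=\sum_\alpha\max(-\alpha\cdot\mu,0)-r(\mu), \]
where the sums run over all monomials of degree $d$. By symmetry $\sum_\alpha\alpha\cdot\mu=b\,h(\mu)$, so
\[ \varphi=bh+e. \]
On the cone of increasing vectors, $\varphi$ is convex and positively homogeneous, hence subadditive. Two cocharacters will be important:
\[ \nu=(-1,0,\dots,0,d-1)\qquad\text{and}\qquad\zeta=(1/d,\dots,1/d). \]

\subsection{The cone of weights}
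For integers $0\leq k\leq l$ with $l\geq1$ and $k+l\leq n+1$, let
\[ \nu_{k,l}=(\underbrace{-1,\dots,-1}_{k},0,\dots,0,\underbrace{d-1,\dots,d-1}_{l}). \]
Let $\calC$ be the convex cone that these vectors generate. Since $h(\nu_{k,l})=d((d-1)l-k)>0$, the function $h$ is positive on $\calC\smallsetminus0$, and the slice $\calC\cap\{h=1\}$ is compact. We write $\P^j\subset\P^n$ for the subspace $x_{j+1}=\dots=x_n=0$.

\begin{lem}\label{lem:cone}
Let $\mu$ be increasing and not in $\calC$. Then there is an index $j$ with $\mu_j<0$ such that every $f\in W_\mu$ vanishes on $\P^j$, and at most $j$ of its partial derivatives are non-zero on $\P^j$. In particular, $W_\mu$ contains no smooth form.
\end{lem}

\begin{proof}
Suppose first that $(d-1)\mu_j+\mu_{n-j}\geq0$ for every $j$ with $\mu_j<0$. For $t>0$ let $k(t)$ be the number of entries less than $-t$, and let $l(t)$ be the number greater than $(d-1)t$. Our assumption gives $k(t)\leq l(t)$. With $\nu_{0,0}=0$, we then have
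\[ \mu=\int_0^\infty\nu_{k(t),l(t)}\,dt\in\calC, \]
which is excluded.

So there is $j$ with $\mu_j<0$ and $(d-1)\mu_j+\mu_{n-j}<0$. Monomials in $x_0,\dots,x_j$ have negative weight, so $f$ vanishes on $\P^j$. If $\partial f/\partial x_i$ is non-zero on $\P^j$, then $f$ contains a monomial of weight at most $(d-1)\mu_j+\mu_i$, and therefore $i>n-j$. This leaves at most $j$ derivatives, and they have a common zero on $\P^j$.
\end{proof}

\subsection{The Eckardt ray}
A form lies in $W_\nu$ exactly when its restriction to $x_n=0$ does not involve $x_0$. A smooth form in $W_\nu$ therefore has an Eckardt point at $[1:0:\dots:0]$.

\begin{prop}\label{prop:maxA}
We have $a>b$ and $\varphi(\nu)=a\,h(\nu)$. There is $\eta>0$ such that
\[ \varphi(\mu)\leq a\,h(\mu)-\eta\dist(\mu,\R\nu)\qquad\text{for all }\mu\in\calC. \]
\end{prop}

\begin{proof}
Put $\varepsilon(m)=\binom{m+d-1}{m}-md$, so that $a-b=\varepsilon(n)/(d(d-2))$. We have $\varepsilon(1)=0$ and
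\[ \varepsilon(m)-\varepsilon(m-1)=\binom{m+d-2}{m}-d\geq0\qquad(m\geq2), \]
with equality only for $(m,d)=(2,3)$. Thus $\varepsilon(n)>\varepsilon(m)\geq0$ for $1\leq m<n$.

Consider a generator $\nu_{k,l}$, and let $m=n+1-l$. A monomial involving one of the last $l$ variables has non-negative weight. Among the monomials in the first $m$ variables, the exponents of any one variable sum to $\binom{m+d-1}{m}$. Hence
\[ e(\nu_{k,l})=k\binom{m+d-1}{m}-k(n+1-k)-(d-1)lm. \]
There are three cases.
\begin{itemize}
\item If $k=l=1$, then $e=\varepsilon(n)$ and $h=d(d-2)$, so $\varphi(\nu)=a\,h(\nu)$.
\item If $k=0$, then $e\leq0<(a-b)h$.
\item If $k\geq1$ and $l\geq2$, then $1\leq m<n$. Using $l\geq k$, we get $e\leq k\,\varepsilon(m)<k\,\varepsilon(n)\leq(a-b)h$.
\end{itemize}
So $ah-\varphi$ is positive on every generator other than $\nu$. For $\mu=\sum t_{k,l}\nu_{k,l}$ with $t_{k,l}\geq0$, subadditivity gives
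\[ a\,h(\mu)-\varphi(\mu)\gg\sum_{(k,l)\neq(1,1)}t_{k,l}\gg\dist(\mu,\R\nu).\qedhere \]
\end{proof}

\subsection{The exceptional set}
For increasing $\mu$ consider the proper morphism
\[ \pi_\mu\colon G\times^{P_\mu}W_\mu\to V. \]

\begin{defn}\label{defn:Z}
We call $\mu$ \textit{exceptional} if $W_\mu\neq V$ and $\pi_\mu$ is either not surjective or generically finite. Let $Z$ be the union of the finitely many sets $G(K)\cdot W_\mu(K)$ with $\mu$ exceptional.
\end{defn}

\begin{lem}\label{lem:thin}
Suppose that $W_\mu\neq V$ and that $\pi_\mu$ is surjective.
\begin{enumerate}
\item If $\pi_\mu$ is generically finite, its degree is divisible by $d$. In particular, $Z$ is thin.
\item Otherwise $e(\mu)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
A form $f$ defines a section of the homogeneous bundle $\mathcal{E}$ on $G/P_\mu$ with fiber $V/W_\mu$, and the zero scheme of this section is $\pi_\mu^{-1}(f)$. For general $f$ it is empty if $\pi_\mu$ is not surjective. Otherwise it is non-empty of codimension $\operatorname{rk}\mathcal{E}$. Hence $\pi_\mu$ is surjective if and only if $c_{\mathrm{top}}(\mathcal{E})\neq0$, a condition independent of the ground field. In case (1), the degree of $\pi_\mu$ is the degree of this class.

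On the full flag variety, $c_{\mathrm{top}}(\mathcal{E})$ pulls back to $\prod_{\alpha\cdot\mu<0}(\alpha\cdot\xi)$, where $\xi_0,\dots,\xi_n$ are the tautological Chern roots. Since $x_0^d\notin W_\mu$, one factor is $d\xi_0$. The full flag variety is a tower of projective bundles over $G/P_\mu$, so pullback of Chow groups is a split injection. Therefore $c_{\mathrm{top}}(\mathcal{E})$ is divisible by $d$, which proves (1).

For (2), the first paragraph allows us to work over $\mathbb{C}$. By generic smoothness and equivariance, there is $f\in W_\mu$ with $\mathfrak{g}f+W_\mu=V$, where $\mathfrak{g}$ is the Lie algebra of $G$. For $t\geq0$, let $\mathfrak{g}^{\geq-t}$ and $V^{\geq-t}$ be the sums of the weight spaces of weight at least $-t$. Acting on $f$ induces a surjection
\[ \mathfrak{g}/\mathfrak{g}^{\geq-t}\to V/V^{\geq-t}. \]
So the integrand in
\[ e(\mu)=\int_0^\infty\left(\dim V/V^{\geq-t}-\dim\mathfrak{g}/\mathfrak{g}^{\geq-t}\right)dt \]
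is never positive. For small $t$ it equals $\dim V/W_\mu-\dim G/P_\mu$, which is negative.
\end{proof}

\begin{prop}\label{prop:maxB}
We have $\varphi(\zeta)=b\,h(\zeta)$. There is $\eta>0$ such that
\[ \varphi(\mu)\leq b\,h(\mu)-\eta\dist(\mu,\R\zeta) \]
whenever $W_\mu(K)$ contains a smooth form outside $Z$.
\end{prop}

\begin{proof}
Such a $\mu$ lies in the set $\calC^\circ$ of those $\mu\in\calC$ for which $W_\mu$ is not contained in $W_{\mu'}$ for any exceptional $\mu'$. This set is stable under positive scaling. It is closed, because $\mu_j\to\mu$ implies $W_{\mu_j}\subset W_\mu$ for large $j$.

Let $\mu\in\calC^\circ\smallsetminus\R\zeta$. If $W_\mu=V$, then $e(\mu)=-r(\mu)<0$. Otherwise $e(\mu)<0$ by Lemma \ref{lem:thin}(2), since $\mu$ is not exceptional. Near the ray through $\zeta$ we have $e=-r$, and $r$ is comparable to the distance from $\R\zeta$. Away from this ray, $-e$ has a positive lower bound on the compact set $\calC^\circ\cap\{h=1\}$. Homogeneity completes the proof.
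\end{proof}

\section{Sieving to minimal equations}\label{sec:sieve}

From now on $\lambda$ denotes either $\nu$ or $\zeta$, and we decompose $V=V_-\oplus V_0\oplus V_+$ according to the sign of the $\lambda$-weight. For $\lambda=\zeta$ we have $V=V_+$. For $\lambda=\nu$, the elements of $V_0$ are the forms
\begin{equation}\label{eqn:f0}
f_0=c\,x_0^{d-1}x_n+g(x_1,\dots,x_{n-1}),
\end{equation}
and $V_+$ is spanned by the monomials divisible by $x_n$, other than $x_0^{d-1}x_n$.

\subsection{Non-stable forms}
In this subsection the ground field is algebraically closed. A singular point of a hypersurface is \textit{ordinary} if the quadratic term of a local equation defines a smooth quadric in $\P^{n-1}$.

\begin{lem}\label{lem:sing}
Every $f\in\Sigma$ either has a singular point that is not ordinary, or vanishes on a line through two distinct singular points.
\end{lem}

\begin{proof}
We may assume that $f\in W_\mu$ with $\mu\neq0$ and $h(\mu)\leq0$. Then $\mu\notin\calC$. Let $j$ be the index given by Lemma \ref{lem:cone}.

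Suppose that $j\geq1$. The singular scheme of $f$ meets $\P^j$ in a scheme cut out by at most $j$ forms of degree $d-1\geq2$. By B\'ezout's theorem, this scheme has two distinct points or a non-zero tangent vector. Recall that $f$ vanishes on $\P^j$. In the first case it therefore vanishes on the line through the two points. In the second, the tangent vector is a singular point of the tangent quadric.

Suppose that $j=0$, so that $\mu_0<0$ and $[1:0:\dots:0]$ is singular. Assume that this point is ordinary. We claim that
\[ (d-2)\mu_0+\mu_i+\mu_{n+1-i}\geq0\qquad(1\leq i\leq n). \]
By symmetry we may take $i\leq n+1-i$. If the inequality fails, the tangent quadric has no monomial $x_sx_t$ with $s\leq i$ and $t\leq n+1-i$. It then vanishes on the span of the first $i$ coordinate vectors, and at most $i-1$ of its derivatives are non-zero there. So it is singular, which proves the claim. Summing over $i$ gives
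\[ 2\sum_{i=0}^n\mu_i\geq-(n(d-2)-2)\,\mu_0>0, \]
because $n(d-2)>2$. This contradicts $h(\mu)\leq0$.
\end{proof}

\begin{lem}\label{lem:codim}
Let $f_0\in V_0$. If $L=f_0+V_+$ contains a smooth form, then $\Sigma\cap L$ has codimension at least two in $L$. For $\lambda=\nu$, it contains a smooth form exactly when $c\neq0$ and $g$ is smooth in (\ref{eqn:f0}).
\end{lem}

\begin{proof}
Let $\lambda=\nu$. If $c=0$, every $f\in L$ is singular at $[1:0:\dots:0]$. If $g$ has a singular point, then $f$ and all its derivatives except $\partial f/\partial x_n$ vanish on a line, and again $f$ is singular. So assume that $c\neq0$ and that $g$ is smooth. Then no $f\in L$ has a singular point on $x_n=0$.

We work in the affine chart $x_n=1$. There $V_+$ contains every polynomial of degree at most two without an $x_0^2$ term. The members of $L$ singular at a given point $y$ thus form an affine subspace of codimension $n+1$. In particular $L$ has both singular and smooth members. In this subspace, all coefficients of the tangent quadric at $y$ can be chosen freely, except possibly that of $x_0^2$. As $n\geq2$, some choice is smooth. Letting $y$ vary, we see that the forms with a non-ordinary singular point have codimension at least two.

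Next suppose that $f\in L$ is singular at $y\neq y'$ and vanishes on the line through them. The top-degree part of $f$ is $g$, so $g(y-y')=0$. The possible pairs $(y,y')$ therefore form a set of dimension at most $2n-1$. The line is not parallel to the $x_0$-axis, since $f$ has leading term $c\,x_0^{d-1}$ on such lines. Choose a coordinate $s=x_i$ with $i\geq1$ that is non-constant on the line, and affine-linear equations $z_1,\dots,z_{n-1}$ for the line. The $2n+1$ polynomials
\[ 1,\quad s,\quad s^2,\quad z_k,\quad sz_k\qquad(1\leq k\leq n-1) \]
lie in $V_+$, and no non-zero combination of them is singular at both $y$ and $y'$. So each pair imposes at least $2n+1$ conditions, and these forms also have codimension at least two. By Lemma \ref{lem:sing}, this proves the case $\lambda=\nu$.

It follows that some singular form lies outside $\Sigma$. Hence $\Sigma$ is a proper closed subset of the irreducible hypersurface $\Delta=0$, which proves the case $\lambda=\zeta$.
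\end{proof}

\subsection{The sieve}
\begin{notn}
Write $K$ as a finite separable extension of $K_0=\QQ$ or $K_0=\F_q(t)$, and let $S$ be the set of places above $\infty$. Let $\varpi$ be the idele that is $1$ outside $S$ and equals, at every place of $S$, a fixed real number greater than one or the element $t$, respectively. Put
\[ Q=|\varpi|>1,\qquad s=\lambda(\varpi)\in G(\A),\qquad\sigma=\sum_\alpha\max(\alpha\cdot\lambda,0). \]
We normalize the Haar measure on $V_+(\A)$ so that $V_+(K)$ has covolume one.
\end{notn}

We use the following form of the Ekedahl sieve.

\begin{thm}[{\cite[Lemma 5.1]{Poo}}]\label{thm:poonen}
Let $A$ be $\Z$ or $\F_q[t]$, and let $F_1,F_2\in A[y_1,\dots,y_m]$ be coprime over the fraction field. Consider the set of $y\in A^m$ for which some prime of norm at least $M$ divides both $F_1(y)$ and $F_2(y)$. Its upper density, in boxes all of whose sides tend to infinity, tends to zero as $M\to\infty$.
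\end{thm}

\begin{prop}\label{prop:density}
Let $f_0\in V_0(K)$, and let $\gamma_j\to\gamma$ in $G(\A)$, with $\gamma_j=\gamma$ outside $S$. Then
\[ \lim_{j\to\infty}Q^{-j\sigma}\sum_{x\in V_+(K)}w\left(\gamma_j^{-1}s^{-j}(f_0+x)\right)=\int_{V_+(\A)}w\left(\gamma^{-1}(f_0+x)\right)dx. \]
For $\lambda=\zeta$, the limit is unchanged if we omit the terms with $x\in Z$.
\end{prop}

\begin{proof}
If $f_0+V_+$ contains no smooth form, both sides vanish, so assume that it does. The counting measures on the lattices $s^{-j}V_+(K)$, multiplied by $Q^{-j\sigma}$, converge vaguely to the Haar measure on $V_+(\A)$. Indeed, after imposing a congruence condition outside $S$, this is the convergence of Riemann sums at the places in $S$.

For a finite set of places $T\supset S$, define $w^T$ by replacing $w_v$ with the indicator function of $V(\calO_v)$ for $v\notin T$. This function is bounded and of compact support. It is continuous wherever the components at $T$ are smooth, which on $\gamma^{-1}(f_0+V_+(\A))$ excludes only a null set. Hence the formula holds with $w^T$ in place of $w$. As $T$ grows, its right side decreases to the integral of $w$.

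To compare the left sides, use Lemma \ref{lem:codim} to choose coprime polynomials $F_1,F_2$ on $V_+$ over $K$ that vanish whenever $f_0+x\in\Sigma$. Let $T$ be large. By Lemma \ref{lem:weights}(1), if the terms for $w$ and $w^T$ differ at $x$, then $F_1(x)$ and $F_2(x)$ vanish modulo some $v\notin T$. All the $x$ that contribute lie in one free module of finite rank over $A=\Z$ or $\F_q[t]$. They lie there in a box with $O(Q^{j\sigma})$ points, whose sides tend to infinity. The norms of $F_1$ and $F_2$ from $K$ to $K_0$ are coprime polynomials on this module: over a separable closure, they are products of conjugates of the $F_i$ in disjoint sets of variables. By Theorem \ref{thm:poonen}, the upper limit of the difference between the two left sides tends to zero as $T$ grows. This proves the formula.

For the last assertion, let $\mu$ be exceptional and put $Z_v=G(K_v)\cdot W_\mu(K_v)$. This set is closed and $G(K_v)$-invariant. Replace $w$ by $w^T$ and impose the condition $Z_v$ at each $v\in T$. The upper limit of the terms with $x\in G(K)\cdot W_\mu(K)$ is then at most a constant times
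\[ \prod_{v\in T\smallsetminus T_0}\vol\left(Z_v\cap V(\calO_v)\right), \]
where $T_0$ is a fixed finite set and $V(\calO_v)$ has volume one. We show that this product tends to zero.

If $\pi_\mu$ is not surjective, then $Z_v$ is a null set. The same holds if $\pi_\mu$ is generically finite and inseparable, since it is then a map between smooth varieties of the same dimension with identically zero Jacobian. In the remaining case, $\pi_\mu$ is separable of degree at least two by Lemma \ref{lem:thin}. Its source is geometrically irreducible, so its geometric monodromy group is transitive and contains an element without fixed points. By the Chebotarev theorem, for infinitely many $v$ a fixed positive proportion of the points of $V$ over the residue field have no rational preimage. As $\pi_\mu$ is proper, their lifts to $V(\calO_v)$ lie outside $Z_v$.
\end{proof}

\section{Counting hypersurfaces}\label{sec:count}

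We treat the two theorems together, by letting
\[ (Y,\lambda,\kappa)=(V^{\sm}(K),\,\nu,\,a)\qquad\text{or}\qquad(Y,\lambda,\kappa)=(V^{\sm}(K)\smallsetminus Z,\,\zeta,\,b). \]
In both cases $\varphi(\lambda)=\kappa\,h(\lambda)$. Put $R=|\chi(s)|=Q^{h(\lambda)}$.

\subsection{Upper bounds}
Let $U\subset G$ be the group of substitutions $x_i\mapsto x_i+\sum_{j>i}u_{ij}x_j$. Reduction theory \cite{Spr}, together with compactness of the norm-one idele class group, gives a compact set $\Omega_0\subset G(\A)$ with
\[ G(\A)=\bigcup_\mu G(K)\,U(\A)\,\mu(\varpi)\,\Omega_0, \]
where $\mu$ runs over increasing cocharacters. Let $\mathfrak{S}_\mu$ be the image of the $\mu$-th term in $G(K)\backslash G(\A)$. The quotient $U(K)\backslash U(\A)$ is compact, and conjugation by $\mu(\varpi)^{-1}$ does not expand $U(\A)$. So there is a compact set $\Omega_1$, independent of $\mu$, such that $\mathfrak{S}_\mu$ lies in the image of $\mu(\varpi)\Omega_1$. In particular $|\chi|\asymp Q^{h(\mu)}$ on $\mathfrak{S}_\mu$.

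\begin{lem}\label{lem:upper}
There is $\eta>0$ such that
\[ \int_{\mathfrak{S}_\mu}\Theta_Y\ll Q^{\kappa h(\mu)-\eta\dist(\mu,\R\lambda)}. \]
If $Y'$ is the set of smooth forms without a rational Eckardt point, then $I_{Y'}(B)\ll B^{a-\eta'}$ for some $\eta'>0$.
\end{lem}

\begin{proof}
Left translation by $\mu(\varpi)$ multiplies the measure on $U(\A)\backslash G(\A)$ by $Q^{-r(\mu)}$. Hence $\vol\mathfrak{S}_\mu\ll Q^{-r(\mu)}$.

Suppose that $\gamma\in\mu(\varpi)\Omega_1$ and $w(\gamma^{-1}f)\neq0$. The coefficient of $x^\alpha$ in $f$ lies in $K\cap\varpi^{\alpha\cdot\mu}C$, for a fixed compact set $C\subset\A$. This intersection has $O(Q^{\max(\alpha\cdot\mu,0)})$ elements, so the integral is $O(Q^{\varphi(\mu)})$. By the product formula, the coefficient vanishes if $\alpha\cdot\mu<-c_0$, for a constant $c_0$. Thus $f\in W_{\mu'}$, where $\mu'=\mu+c_0\zeta$. If the integral is non-zero, then $\mu'\in\calC$ by Lemma \ref{lem:cone}, and Proposition \ref{prop:maxA} or \ref{prop:maxB} applies to $\mu'$. Passing from $\mu'$ to $\mu$ changes each term by $O(1)$, which proves the first bound.

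If $f\in Y'$, then $f\notin W_\nu$, so $f$ contains a monomial involving $x_0$ but not $x_n$. This gives $\mu'_0+(d-1)\mu'_{n-1}\geq0$, a closed condition that fails for $\nu$. By compactness of $\calC\cap\{h=1\}$, we get $\dist(\mu',\R\nu)\gg h(\mu')$. Summing the first bound over these $\mu$, subject to $Q^{h(\mu)}\ll B$, proves the second.
\end{proof}

\subsection{The limit along a ray}
Write $P=P_\lambda=MU_P$, where $M$ is the centralizer of $\lambda$ and $U_P$ is the unipotent radical. For $\lambda=\zeta$ we have $P=M=G$. Give $U_P(K)\backslash U_P(\A)$ volume one. On
\[ \mathcal{X}=M(K)U_P(\A)\backslash G(\A) \]
we define
\[ \Theta_\infty(\gamma)=\sum_{f_0\in V_0(K)}\int_{V_+(\A)}w\left(\gamma^{-1}(f_0+x)\right)dx. \]
This is well defined, since $M(K)$ permutes the terms and $U_P(\A)$ acts on each $f_0+V_+(\A)$ by unipotent affine maps.

\begin{lem}\label{lem:limit}
Let $\Omega\subset G(\A)$ be compact, with image $[\Omega]$ in $\mathcal{X}$. Let $D_j$ be the image of $U_P(\A)s^j\Omega$ in $G(K)\backslash G(\A)$. Then
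\[ \lim_{j\to\infty}R^{-j\kappa}\int_{D_j}\Theta_Y=\int_{[\Omega]}\Theta_\infty. \]
\end{lem}

\begin{proof}
We first show that $P(K)\backslash P(K)U_P(\A)s^j\Omega$ maps bijectively to $D_j$ for large $j$. Suppose that $\delta\in G(K)$ carries one point of $U_P(\A)s^j\Omega$ to another. After multiplying $\delta$ on both sides by elements of $U_P(K)$, we have $\delta\in s^j\Omega's^{-j}$, with $\Omega'$ compact and independent of $j$. Let $\delta$ act by conjugation on the algebra of square matrices of size $n+1$. Its entries that lower the $\lambda$-weight have idelic norm tending to zero, so they vanish for large $j$. Thus $\delta$ preserves the block triangular subalgebra of non-negative weight, and $\delta\in P(K)$.

Translation by $s^j$ multiplies the measure on $\mathcal{X}$ by $Q^{-jr(\lambda)}$, and $R^\kappa=Q^{\sigma-r(\lambda)}$. For large $j$ we obtain
\[ R^{-j\kappa}\int_{D_j}\Theta_Y=\int_{[\Omega]}\int_{U_P(K)\backslash U_P(\A)}Q^{-j\sigma}\,\Theta_Y(us^j\gamma)\,du\,d\gamma. \]
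Take $\gamma\in\Omega$ and $u$ in a compact set of representatives, and put $\gamma_j=s^{-j}us^j\gamma$. Then
\[ \Theta_Y(us^j\gamma)=\sum_{f\in Y}w(\gamma_j^{-1}s^{-j}f). \]
The $\gamma_j$ stay in a fixed compact set. For large $j$, a contributing form therefore has zero component in $V_-$, its component in $V_0$ lies in a fixed finite set, and the sum is $O(Q^{j\sigma})$. Moreover $\gamma_j\to u'\gamma$, where $u'$ is obtained from $u$ by replacing its components in $S$ with the identity. By Proposition \ref{prop:density}, the integrand tends to $\Theta_\infty(u'\gamma)=\Theta_\infty(\gamma)$. Dominated convergence finishes the proof.
\end{proof}

\begin{prop}\label{prop:J}
For every $B>0$, the integral
\begin{equation}\label{eqn:J}
J(B)=\int_{\gamma\in\mathcal{X},\ |\chi(\gamma)|\leq B}\Theta_\infty(\gamma)\,d\gamma
\end{equation}
is finite and positive, and $R^{-j\kappa}I_Y(BR^j)\to J(B)$ as $j\to\infty$.
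\end{prop}

\begin{proof}
Only the $\mathfrak{S}_\mu$ with $h(\mu)\leq jh(\lambda)+O(1)$ meet the region $|\chi|\leq BR^j$. Summing Lemma \ref{lem:upper} over these $\mu$ gives $I_Y(BR^j)\ll R^{j\kappa}$. The same sum shows that, given $\epsilon>0$, there is a finite set $F$ of cocharacters such that the $\mu\notin j\lambda+F$ contribute at most $\epsilon R^{j\kappa}$, for all $j$. The rest of the region lies in $D_j$, provided that the compact set $\Omega\subset\{|\chi|\leq B\}$ contains
\[ \{|\chi|\leq B\}\cap\bigcup_{\mu\in F}\mu(\varpi)\Omega_1. \]
Applying Lemma \ref{lem:limit} and letting $\Omega$ grow, we obtain the limit and the finiteness of $J(B)$.

For positivity, Lemma \ref{lem:codim} lets us choose a smooth $f\in V_0(K)\oplus V_+(K)$, with component $f_0$ in $V_0$. By Lemma \ref{lem:weights}, the $\gamma\in G(\A)$ with $w_v(\gamma_v^{-1}f)>0$ for all $v$ contain a non-empty open set. For such $\gamma$, the term of $\Theta_\infty(\gamma)$ indexed by $f_0$ is a product of local integrals. Each is positive by continuity. By Lemmas \ref{lem:weights}(1) and \ref{lem:codim}, almost all of them are $1-O(q_v^{-2})$, where $q_v$ is the size of the residue field. So the product is positive, and $J(B)>0$ for large $B$. The limit formula gives $J(BR)=R^\kappa J(B)$, hence positivity for all $B$.
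\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Suppose that $K$ is a function field. Then $N_Y=I_Y$ by Corollary \ref{cor:unfold}, and $R$ is a power of $q$. Apply Proposition \ref{prop:J} to representatives of the finite group $q^{\Z}/R^{\Z}$. We obtain $N_Y(B)\sim J(B)$, and $J(B)/B^\kappa$ is a positive periodic function of $\log_qB$.

Suppose that $K$ is a number field. Corollary \ref{cor:unfold}, Proposition \ref{prop:J} and the monotonicity of $N_Y$ give
\[ 0<\limsup_{B\to\infty}\frac{N_Y(B)}{B^\kappa}\leq(R\theta^2)^\kappa\liminf_{B\to\infty}\frac{N_Y(B)}{B^\kappa}<\infty. \]
The function $N_Y$ does not depend on $\theta$ or $\varpi$, and we may choose these so that $R\theta^2$ is arbitrarily close to one. Hence $N_Y(B)/B^\kappa$ has a finite positive limit.

This proves both asymptotic formulas. The bound for hypersurfaces without a rational Eckardt point follows from Lemma \ref{lem:upper} and Corollary \ref{cor:unfold}, and $Z$ is thin by Lemma \ref{lem:thin}.
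\end{proof}

\end{document}
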